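\documentclass[reqno,12pt]{article}
\usepackage{palatino}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator*{\res}{Res}
\def\I{\mathrm{i}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}

\begin{document}

\title{Integrable point vortex systems on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We determine all cases in which the motion of $n\geq 3$ point vortices on a closed oriented surface with a real analytic metric is Liouville integrable by meromorphic first integrals. The strengths are arbitrary non-zero real numbers and the genus is arbitrary. There are exactly two cases: three vortices on a round sphere, and three vortices of total strength zero on a flat torus. The proof rests on a complex version of the dipole limit, in which two vortices at distance zero move along a null geodesic.

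For two vortices, integrability turns out not to require any continuous symmetry, as we show by an explicit family of metrics on the sphere. A last section treats planar domains. In particular, four or more vortices in the plane are not integrable in the above sense for any choice of strengths. Two auxiliary lemmas are proved in appendices.
\end{abstract}


\section{Introduction}

This paper concerns the problem of finding all integrable systems of three or more point vortices. Three vortices in the plane are integrable, by the work of Gr\"obli and Poincar\'e. So are three vortices on a round sphere, and three vortices of total strength zero on a flat torus \cite{Stremler-Aref}. All these cases are explained by symmetry, see the survey \cite{Modin-Viviani}. Further vortices, or less symmetry, are expected to destroy integrability, compare \cite{Khesin-Misiolek-Shnirelman}.

The proofs of non-integrability known to us are perturbative in the strengths. S.~L.~Ziglin \cite{Ziglin-1980} treated three vortices in the plane together with a fourth of negligible strength. J.~Koiller and S.~P.~Carvalho \cite{Koiller-Carvalho} treated two strong opposite vortices and two weak ones, and M.~Castilla, V.~Moauro, P.~Negrini and W.~M.~Oliva \cite{Castilla} treated four positive vortices of which one is weak. There are results of a similar kind for the sphere \cite{Bagrets} and the half-plane \cite{Yang}, and numerical evidence for tori \cite{Kilin-Artemova, Grotta-Gustafsson-Koiller}. These works leave open whether some other choice of strengths, or of surface, is integrable.

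We answer this question for meromorphic first integrals (Theorem~\ref{thm:main}). \emph{On a closed oriented surface with a real analytic metric, $n\geq 3$ vortices are integrable if and only if $n=3$ and either the surface is a round sphere, or it is a flat torus and the strengths add up to zero.} For $n\geq 4$ the proof applies also to the plane and to planar domains (Theorem~\ref{thm:plane}). No strength is assumed to be small and no exceptional values are excluded.

The integrals are only required to be quotients of real analytic functions near one point of total collision (Definition~\ref{def:integrable}). Integrals with worse singularities at every such point are not covered, and we do not construct horseshoes. In these two respects the perturbative results say more, for the strengths to which they apply.

Our starting point is the paper \cite{Gustafsson} by B.~Gustafsson. It gives the Hamiltonian in arbitrary genus, with the circulations as phase variables. It also shows, by Taylor expansion in a holomorphic coordinate, that the metric takes over from the Green function when two opposite vortices come close, so that the pair follows a geodesic. This is Kimura's conjecture, first proved by S.~Boatto and J.~Koiller \cite{Boatto-Koiller}.

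We carry the same limit into the complex domain. When $z$ and $\zeta=\bar z$ are regarded as independent, two vortices can be at distance zero without colliding, namely when $\zeta_1=\zeta_2$ but $z_1\neq z_2$. They then slide along a null geodesic, whatever their strengths (Section~\ref{sec:hamiltonian}). A meromorphic integral must be compatible with this explicit motion, both where two such limits meet and along closed loops on the geodesic. This turns out to be very restrictive.

If three of the vortices have non-zero total strength, we let them form a tight cluster. The rest of the system acts on the cluster as a small strain, and Sections~\ref{sec:planar} and \ref{sec:triple} show that this strain destroys integrability. On a sphere with just three vortices the strain is made up of the Robin function and the projective connection of the metric. Three vortices of total strength zero behave differently, since a tight cluster is then itself a dipole. In Section~\ref{sec:neutral} we show that integrability makes the Gaussian curvature a first integral of the geodesic flow.

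The restriction $n\geq 3$ is essential. Boatto and Koiller \cite{Boatto-Koiller} asked for Liouville surfaces on which the vortex pair is integrable. Section~\ref{sec:list} provides such surfaces having no continuous symmetry. We do not classify the integrable cases with $n\leq 2$.

Several general tools are borrowed. The first order obstruction in Section~\ref{sec:triple} follows Poincar\'e \cite[Ch.~V]{Poincare}. The use of loops in complex time, and the lemma on leading terms in Appendix~1, are due to Ziglin \cite{Ziglin-1982}. Lemma~\ref{lem:corner} is an argument with Darboux polynomials, and the Poisson bracket in Section~\ref{sec:list} is that of E.~K.~Sklyanin \cite{Sklyanin}.


\section{The Hamiltonian in the complex domain}\label{sec:hamiltonian}

\subsection{Notations and standing assumptions}

Let $M$ be a closed connected oriented surface of genus $\mathtt g$, with a real analytic metric $ds=\lambda(z)|dz|$ of Gaussian curvature $\kappa$. Its Green function is written
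$$
G(z,w)=\frac1{2\pi}\big(-\log|z-w|+H(z,w)\big).
$$
The vortices have positions $z_1,\dots,z_n$ and non-zero real strengths $\Gamma_1,\dots,\Gamma_n$, with sum $\Gamma$. We write $z_{jk}=z_j-z_k$, and similarly for other letters. Up to the factor $-4\pi$, the Hamiltonian in \cite[Section~4]{Gustafsson} is
\begin{equation}\label{H}
\begin{split}
\HH={}&\sum_{j<k}\Gamma_j\Gamma_k\log|z_{jk}|^2-\sum_j\Gamma_j^2\log\lambda(z_j)\\
&-\sum_{j,k}\Gamma_j\Gamma_kH(z_j,z_k)-\mathcal Q\Big(c+\sum_j\Gamma_jU(z_j)\Big).
\end{split}
\end{equation}
Here $c\in\R^{2\mathtt g}$ is the vector of circulations around a homology basis, drawn so as to avoid the points under consideration. The quadratic form $\mathcal Q$ is positive definite, and $dU$ is a vector whose entries form a basis of the harmonic one-forms. Up to a constant factor the symplectic form is
$$
\Omega=\sum_j\Gamma_j\lambda(z_j)^2\,dz_j\wedge d\bar z_j+\Omega_c .
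$$
If $\Gamma\neq0$, then $\Omega_c$ is a symplectic form in $c$ with constant coefficients, and the number of degrees of freedom is $N=n+\mathtt g$. If $\Gamma=0$, then $c$ is an arbitrary fixed parameter, $\Omega_c$ is absent, and $N=n$.

\begin{definition}\label{def:integrable}
The system is \emph{integrable near} a point of phase space, collision points being allowed, if there are functions $F_1,\dots,F_{N-1}$, each a quotient of two convergent power series at that point, such that $\HH,F_1,\dots,F_{N-1}$ Poisson commute and are functionally independent. It is \emph{integrable} if it is integrable near some point with $z_1=\dots=z_n$.
\end{definition}

This includes Liouville integrability by functions which are real analytic, or real meromorphic, on all of $M^n$ (or $M^n\times\R^{2\mathtt g}$).

From now on we replace $\bar z$ by an independent variable $\zeta$, and write $\lambda(z,\zeta)$ etc.\ for the analytic continuations. Locally $H(z,w)$ is the sum of $\varphi(z)+\varphi(w)$, where $\Delta\varphi=2\pi/{\rm area}(M)$, and a function which is harmonic in each variable. Therefore
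\begin{equation}\label{Hcomplex}
\begin{split}
\HH={}&\sum_{j<k}\Gamma_j\Gamma_k\log(z_{jk}\zeta_{jk})-\sum_j\Gamma_j^2\log\lambda(z_j,\zeta_j)-\mathcal Q(c)\\
&+\sum_j\Gamma_j\big(f(z_j)+\bar f(\zeta_j)-2\Gamma\varphi(z_j,\zeta_j)\big)\\
&+\sum_{j,k}\Gamma_j\Gamma_k\big(h(z_j,z_k)+l(z_j,\zeta_k)+\bar h(\zeta_j,\zeta_k)\big),
\end{split}
\end{equation}
with $f$, $h$, $l$ holomorphic and $h$ symmetric. Only $f$ depends on $c$. The differential $df$ depends linearly on $c$ and runs through all holomorphic one-forms on $M$.

A coordinate $z$ centered at $w\in M$ is called \emph{normal} (in the sense of Bochner) if $\lambda(z,0)=\lambda(0,\zeta)=1$. Any coordinate centered at $w$ gives a normal one, namely $\lambda(0,0)^{-1}\int_0^z\lambda(z,0)^2dz$.

\subsection{Pairs at distance zero}

Set
$$
x=x(z,\zeta)=\int_0^z\lambda(z,\zeta)^2\,dz .
$$
Then $\Omega=\sum\Gamma_j\,dx_j\wedge d\zeta_j+\Omega_c$. Our conventions are $\{x_j,\zeta_j\}=1/\Gamma_j$ and $\dot F=\{F,\HH\}$. In a normal coordinate at $w$ we have, with $\kappa_0=\kappa(w)/4$,
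\begin{equation}\label{normal}
\begin{split}
\log\lambda&=-z\zeta\big(\kappa_0+\OO(|z|+|\zeta|)\big),\\
x&=z-z^2\zeta\big(\kappa_0+\OO(|z|+|\zeta|)\big).
\end{split}
\end{equation}

On a curve $\zeta={\rm constant}$ the geodesic equation $\ddot z+r\dot z^2=0$, where $r=2\,\partial_z\log\lambda$, says that $\dot x$ is constant. So these curves are null geodesics, with $x$ as an affine parameter. After multiplication by $\zeta_{12}$ the Hamiltonian vector field extends to the hypersurface $\zeta_1=\zeta_2$, where it reduces to
$$
\dot x_1=\Gamma_2,\qquad \dot x_2=-\Gamma_1,
$$
all other coordinates being at rest. The Green function has disappeared. This is the complex form of the dipole limit.

When $s=\Gamma_1+\Gamma_2\neq0$ we use coordinates adapted to this motion:
\begin{equation}\label{tp}
x_1=x+\Gamma_2t,\quad x_2=x-\Gamma_1t,\quad
\zeta_1=\zeta+\frac{p}{\Gamma_1s},\quad \zeta_2=\zeta-\frac{p}{\Gamma_2s}.
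\end{equation}
With $a=\Gamma_1\Gamma_2$ we have $x_{12}=st$ and $\zeta_{12}=p/a$. The two vortices contribute $dt\wedge dp+s\,dx\wedge d\zeta$ to $\Omega$. Note that $t$ is not the physical time, which will be denoted by $T$.


\section{Three planar vortices in a strain}\label{sec:planar}

In this section we consider three vortices in the plane with $\gamma=\Gamma_1+\Gamma_2+\Gamma_3\neq0$ and with center of vorticity at the origin. The complex phase space is $E\times E$, where $E=\{x\in\C^3:\sum\Gamma_jx_j=0\}$. The Hamiltonian and the angular momentum are
$$
\HH_0=\sum_{i<j}\Gamma_i\Gamma_j\log(x_{ij}\zeta_{ij}),\qquad L=\sum_j\Gamma_jx_j\zeta_j .
$$
The vector field $X=\{\cdot,\HH_0\}$ is given by
$$
\dot x_i=\sum_{j\neq i}\frac{\Gamma_j}{\zeta_{ij}},\qquad \dot\zeta_i=-\sum_{j\ne i}\frac{\Gamma_j}{x_{ij}}.
$$
A function $F$ has \emph{weight} $k$ if $F(\theta x,\zeta/\theta)=\theta^kF(x,\zeta)$, that is, if $\{F,L\}=kF$. The strains which will occur are the following polynomials on $E$:
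\begin{equation}\label{Wk}
W_k=\sum_{i<j}\Gamma_i\Gamma_jx_{ij}^k\quad(k=2,4,6,\dots),\qquad W_3=\sum_j\Gamma_jx_j^3 .
\end{equation}
We note that $W_2=\gamma\sum\Gamma_jx_j^2$.

\subsection{Rational functions near the null hypersurfaces}

\begin{lemma}\label{lem:corner}
Let $u=x_{ij}$ and $v=\zeta_{kl}$ satisfy $\{u,v\}\neq0$ and $\Gamma_i\Gamma_j\Gamma_k\Gamma_l>0$. Let $F$ be rational and $XF$ a polynomial. Then, near a generic point of $Z=\{u=v=0\}$, the poles of $F$ lie in $\{uv=0\}$.
\end{lemma}

\begin{proof}
Near a generic point of $Z$ the field $Y=uvX$ is holomorphic, vanishes on $Z$, and is tangent to $u=0$ and to $v=0$. On $Z$,
$$
Yu/u=\{u,v\}\,\Gamma_k\Gamma_l,\qquad Yv/v=-\{u,v\}\,\Gamma_i\Gamma_j .
$$
These two numbers have opposite signs. Suppose that an irreducible factor $B$ of the denominator of $F$, not a multiple of $u$ or $v$, vanishes on $Z$. Since $XF$ has no pole along $B=0$, the quotient $YB/B$ is holomorphic at generic points of $Z$. On $v=0$ we have $B=u^mb$, with $m\geq1$ and $b|_Z\not\equiv0$. Hence $YB/B=m\,Yu/u$ on $Z$. Restricting instead to $u=0$ gives $YB/B=m'\,Yv/v$ on $Z$, with $m'\geq1$. This is a contradiction.
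\end{proof}

If $\Gamma_1+\Gamma_2\neq0$, let $\pi_{12}:E\to E$ be the map which replaces $x_1$ and $x_2$ by their center of vorticity, and let $A_{12}=\Gamma_3(\Gamma_1+\Gamma_2)$. Other pairs of indices are treated in the same way.

\begin{lemma}\label{lem:binary}
Assume $\Gamma_1+\Gamma_2\neq0$. Let $F$ be rational of weight $k\neq0$, with $XF=W(x)$ a polynomial in $x$. Then $F$ has no pole along $x_{12}=0$ or $\zeta_{12}=0$, and on both these hypersurfaces
\begin{equation}\label{restriction}
F=\frac{L\cdot W(\pi_{12}x)}{kA_{12}} .
\end{equation}
If $W=0$, then $F=0$.
\end{lemma}

\begin{proof}
We use $t$, $p$ from (\ref{tp}) and $y=(x-x_3,\zeta-\zeta_3)$ as coordinates. Then $L=L_0(y)+tp$ and
$$
\HH_0=a\log(tp)+A_{12}\log L_0(y)+{\rm constant}+\OO(t^2)+\OO(p^2).
$$
Graded by the total degree in $(t,p)$, the vector field is $X=X_{-2}+X_0+\cdots$, where
$$
X_{-2}=\frac a{tp}\big(t\partial_t-p\partial_p\big),\qquad
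X_0=\frac{A_{12}}{L_0}\{\cdot,L_0\}+c_1(y)\,t\partial_p+c_2(y)\,p\partial_t .
$$
By Lemma~\ref{lem:corner}, $F$ is for generic $y$ a Laurent series in $t$, $p$, with exponents bounded from below. Let $F_m$ be its part of degree $m$.

Suppose that all parts of degree less than $m$ vanish, and that either $m\leq0$ or $W=0$. Then $X_{-2}F_m=0$. So $F_m=0$ if $m$ is odd, and $F_m=b(y)(tp)^{m/2}$, with $b$ of weight $k$, if $m$ is even. The monomial $(tp)^{m/2}$ does not occur in $X_{-2}F_{m+2}$, so its coefficient in $XF$ is $kA_{12}b/L_0$. Therefore $b=0$ if $m<0$ or $W=0$, and $b=L_0W(\pi_{12}x)/(kA_{12})$ if $m=0$. This proves the last statement and shows that $F$ has no terms of negative degree.

If $F$ had a pole along $p=0$, with leading term $b(t,y)p^{-m}$, then the coefficient of $p^{-m-1}$ in $XF$ would give $a\,\partial_tb+mb\,\partial_t\HH_0=0$. Then $b$ would have a pole of order $m$ at $t=0$, giving a term of degree $-2m$ in $F$. So there is no pole along $p=0$, and likewise none along $t=0$. Finally, since $XF$ has no poles, $\partial_tF=0$ on $p=0$ and $\partial_pF=0$ on $t=0$. This gives (\ref{restriction}).
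\end{proof}

\subsection{The strain is not a time derivative}

\begin{proposition}\label{prop:planar}
Every rational first integral of $X$ commutes with $L$. For the polynomials {\rm(\ref{Wk})}, the equation $XF=W_k$ has no rational solution.
\end{proposition}

\begin{proof}
For rational $F$, the coefficient of $\theta^k$ in the Laurent expansion of $F(\theta x,\zeta/\theta)$ at $\theta=0$ is rational of weight $k$. Taking this coefficient commutes with $X$. Two of the strengths have the same sign, so Lemma~\ref{lem:binary} applies to some pair, and the first statement follows. For the second we assume that $XF=W_k$, with $F$ of weight $k$.

\emph{Case 1: no two strengths are opposite.} Choose the labels so that $\Gamma_1\Gamma_3>0$. By the two lemmas, $F$ is holomorphic at generic points of $\{x_{12}=\zeta_{23}=0\}$ and of $\{x_{23}=\zeta_{12}=0\}$. There (\ref{restriction}) must agree with the corresponding formula for the pair $2,3$. Set
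$$
u=-\frac{\Gamma_1+\Gamma_2}{\Gamma_3},\qquad v=-\frac{\Gamma_1}{\Gamma_2+\Gamma_3}.
$$
The numbers $0,1,u,v$ are distinct, since $\gamma\neq0$. The vectors $e=(1,1,u)$ and $e'=(1,v,v)$ lie in $E$, and
$$
\pi_{23}e=e',\qquad \pi_{12}e'=\frac vu\,e,\qquad L(e,e')=\Gamma_1(1-v)\neq0 .
$$
Moreover $W_k(e)=A_{12}\phi(u)$ and $W_k(e')=A_{23}\phi(v)$, where $\phi(u)=(u-1)^k$ for even $k$ and $\phi(u)=(u-1)^2(u+1)/\gamma$ for $k=3$. The two compatibility conditions thus read
$$
\phi(u)=\phi(v),\qquad \phi(v)=(v/u)^k\phi(u).
$$
For $k=3$ they force $\phi(u)=\phi(v)=0$, hence $u=v=-1$. For even $k$ they force $v=-u$ and $(u-1)^k=(u+1)^k$, hence $u=0$. Both conclusions are false.

\emph{Case 2: two strengths are opposite.} We may take the strengths to be $1,-1,\gamma$. As in \cite[Section~7]{Gustafsson} we use center and arrow coordinates, $x_{13}=w+u$, $x_{23}=w-u$, and similarly $\zeta_{13}=\bar w+\bar u$, $\zeta_{23}=\bar w-\bar u$. The barred variables are independent of the others. Then
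$$
\dot u=-\frac{\gamma\bar u}{\bar w^2-\bar u^2},\qquad
\dot{\bar u}=\frac{\gamma u}{w^2-u^2},\qquad
\dot w=-\frac1{2\bar u}+\frac{\gamma\bar w-2\bar u}{\bar w^2-\bar u^2},
$$
and $L=2(u\bar w+\bar uw)-4u\bar u/\gamma$. Put $L=2\delta$ with $\delta$ small, eliminate $\bar w$, and take $w$ as the independent variable.

For $u/\delta$ and $\bar u/\delta$ near $1$, the $w$-derivatives of these two quantities are $\delta w^{-2}$ times functions which are holomorphic for $2\leq|w|\leq\infty$. The solutions with prescribed values near $1$ at $w=\infty$ are therefore single-valued on $|w|\geq2$. They fill an open subset of $E\times E$, so a generic one is not contained in the polar set of $F$. Along it $W_k\,dT=dF$. By continuity,
\begin{equation}\label{period}
\oint_{|w|=2}W_k\,\frac{dw}{\dot w}=0
\end{equation}
for all these solutions.

We compute this integral when $u=\bar u=\delta$ at infinity. Then $\bar w=1-w+\OO(\delta)$. Conservation of $\HH_0$ and the equation for $\dot w$ give
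$$
u\bar u=\delta^2\Big(1+\frac{2\gamma\delta}{w}+\frac{2\gamma\delta}{1-w}+\OO(\delta^2)\Big),\quad
\frac1{\dot w}=-2\bar u\Big(1+\frac{2\gamma\delta}{1-w}+\OO(\delta^2)\Big).
$$
Since $x_3=-2u/\gamma$, we have $W_k=Cuw^{k-1}+u^2S(w)+\OO(u^3)$ with $S$ a polynomial. Here $C=2k\gamma$ for even $k$ and $C=6$ for $k=3$. As $k\geq2$, only the pole at $w=1$ contributes to the leading order. The integral equals $16\pi\I\,C\gamma\,\delta^3+\OO(\delta^4)$, which contradicts (\ref{period}).
\end{proof}


\section{Motion near a triple collision}\label{sec:triple}

\subsection{The strain on a tight triple}

We return to the surface and assume that $\Gamma_1+\Gamma_2+\Gamma_3\neq0$. Consider a point of phase space at which the first three vortices are at $w\in M$, while the others are at distinct points different from $w$. Use a normal coordinate at $w$. Let $V(x)$, $x\in E$, be the value of
$$
\HH-\sum_{i<j\leq3}\Gamma_i\Gamma_j\log(z_{ij}\zeta_{ij})
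$$
for $z_j=x_j$, $\zeta_j=0$ ($j=1,2,3$), all other variables being frozen. By (\ref{Hcomplex}), $V$ is holomorphic and has no linear term, and its quadratic term is a multiple of $W_2$.

\begin{proposition}\label{prop:strain}
Suppose that $V=V(0)+\sigma W_k+\OO(|x|^{k+1})$, where $\sigma\neq0$ and $W_k$ is one of the polynomials {\rm(\ref{Wk})}. Then the system is not integrable near the point in question.
\end{proposition}

\begin{proof}
We use Darboux coordinates $(x,\zeta,y)$ centered at the point. Here $(x,\zeta)\in E\times E$ gives the triple relative to its center of vorticity, and $y\in\C^{2N-4}$ comprises that center and all other variables. The substitution
$$
(x,\zeta,y)\mapsto(\varepsilon x,\ \varepsilon^{2k+1}\zeta,\ \varepsilon^{k+1}y)
$$
multiplies $\Omega$ by a constant. By (\ref{normal}) it turns $\HH$, up to an additive constant, into
\begin{equation}\label{scaled}
\HH_0+\varepsilon^k\sigma W_k+\OO(\varepsilon^{k+1}).
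\end{equation}
It turns a meromorphic first integral into a series $\varepsilon^m(f_0+\varepsilon f_1+\cdots)$ with rational coefficients, and $Xf_0=0$. By Proposition~\ref{prop:planar}, $f_0$ commutes with both $\HH_0$ and $L$. For fixed $y$ we therefore have
$$
df_0=\alpha\,d\HH_0+\beta\,dL,
$$
where $\alpha$ and $\beta$ are rational first integrals of $X$. The term of relative order $\varepsilon^k$ in the bracket with (\ref{scaled}) is $Xf_k+\sigma\{f_0,W_k\}$, and its vanishing means that
$$
X(f_k-\sigma\alpha W_k)=k\sigma\beta\,W_k .
$$
If $\beta\neq0$ we can divide by it and fix a generic $y$, contradicting Proposition~\ref{prop:planar}. Thus $\beta=0$ for every meromorphic first integral. In other words, all leading terms are locally functions of $\HH_0$ and $y$.

Now assume integrability. Suppose first that $\Gamma_1\Gamma_2$, $\Gamma_1\Gamma_3$, $\Gamma_2\Gamma_3$ have rational ratios. Then $\exp(\nu\HH)$ is meromorphic for some $\nu\neq0$, so there are $N$ independent commuting meromorphic integrals. By Lemma~\ref{lem:ziglin} we may assume that their leading terms are independent. Together with $L$, these leading terms are $N+1$ independent commuting functions, which is impossible.

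If the ratios are not all rational, then also $\alpha=0$. Otherwise the level sets of $\HH_0$ would be pieces of algebraic hypersurfaces, invariant under the flow of $L$. Their images under the dominant map $\ell_{ij}=x_{ij}\zeta_{ij}$ to $\C^3$ would lie in algebraic surfaces. But no non-zero polynomial vanishes on a piece of $\sum\Gamma_i\Gamma_j\log\ell_{ij}={\rm constant}$, because distinct monomials restrict to distinct exponentials there. So the leading terms depend on $y$ only. Lemma~\ref{lem:ziglin} provides $N-1$ independent ones, and with $\HH_0$ and $L$ we again have $N+1$ independent commuting functions.
\end{proof}

\subsection{Four or more vortices}\label{sec:four}

Let $n\geq4$. Among four non-zero numbers there are three whose sum is not zero, and we give these the labels $1,2,3$. At a triple collision close to a given total collision, the quadratic term of $V$ is
$$
\Big(-\frac12\sum_{k\geq4}\frac{\Gamma_k}{z_k^2}+\OO(1)\Big)\sum_{j\leq3}\Gamma_jx_j^2 .
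$$
It is non-zero if $z_4$ is sufficiently close to $w$, the remaining vortices being kept fixed. So every neighborhood of a total collision contains points to which Proposition~\ref{prop:strain} applies. The system is not integrable.

\subsection{Three vortices of non-zero total strength}\label{sec:three}

Let $n=3$, $\Gamma\neq0$, and assume integrability. The quadratic term of $V$ must then vanish for all $(w,c)$ in an open set, hence for all $(w,c)$ by analyticity. It depends on $c$ only through $\frac12f''(0)\sum\Gamma_jx_j^2$. In the notation of Appendix~2 this gives $\nabla\omega=0$ for every holomorphic one-form $\omega$, and then $\kappa\omega=0$ by (\ref{commutator}). So either $M$ is a flat torus or $\mathtt g=0$.

On a flat torus $U$ is linear, so the last term in (\ref{H}) is constant on $E$. The function $H$ depends only on the difference of its arguments, and for $\zeta=0$ it restricts to an even holomorphic function $H_0$. Thus
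$$
V={\rm constant}-2\sum_{i<j}\Gamma_i\Gamma_jH_0(x_{ij}).
$$
Since $4\pi\,\partial_z^2G(z,0)=z^{-2}+2H_0''(z)$ is doubly periodic, $H_0$ is not constant. Hence $V-V(0)$ starts with a non-zero multiple of $W_k$ for some even $k$. This contradicts Proposition~\ref{prop:strain}.

Let finally $\mathtt g=0$. In a global coordinate $Z$ on the Riemann sphere, $H$ has the form $\varphi(Z)+\varphi(Z')$ (see \cite{Boatto-Koiller}). Let $\varrho=H(z,z)+\log\lambda$, which is $2\pi$ times the Robin function, and let $q$ be the quadratic differential (\ref{q}). Changing to the normal coordinate and restricting to $\zeta=0$, we get
\begin{align*}
H(x_i,x_j)&=\frac{\varrho(x_i)+\varrho(x_j)}2-\frac12\log\frac{Z(x_i)-Z(x_j)}{x_{ij}\sqrt{Z_z(x_i)Z_z(x_j)}}\\
&=\frac{\varrho(x_i)+\varrho(x_j)}2-\frac1{24}\,q\Big(\frac{x_i+x_j}2\Big)x_{ij}^2+\OO(x_{ij}^4).
\end{align*}
On $E$ we have $\sum_{i<j}\Gamma_i\Gamma_j(x_i+x_j)x_{ij}^2=\Gamma W_3$. Therefore
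$$
V=V(0)+\frac1{12}\big(q-6\nabla^2\varrho\big)W_2+\frac{\Gamma}{24}\big(\nabla q-4\nabla^3\varrho\big)W_3+\OO(|x|^4),
$$
the coefficients being evaluated at $w$. Proposition~\ref{prop:strain} gives first $q=6\nabla^2\varrho$ and then $\nabla q=4\nabla^3\varrho$, identically in $w$. Differentiating the first identity and comparing with the second, we find $\nabla q=0$. By Lemma~\ref{lem:round} the curvature is constant.

The results of this section can be stated as follows.

\begin{theorem}\label{thm:nonneutral}
For $n\geq4$ the system is never integrable. If it is integrable for $n=3$ and $\Gamma\neq0$, then $M$ is a round sphere.
\end{theorem}


\section{Three vortices of total strength zero}\label{sec:neutral}

Throughout this section $n=3$, $\Gamma=0$, and the system is assumed to be integrable. We work near the point of total collision in Definition~\ref{def:integrable}. Identities on $M$ obtained there hold everywhere by analyticity. After relabelling, and possibly changing the signs of $c$ and of all strengths, we have $\Gamma_1\geq\Gamma_3>0>\Gamma_2$.

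\subsection{Periods along a null geodesic}

We use the coordinates (\ref{tp}), in which now $s=-\Gamma_3$. The remaining variables $y=(x,\zeta,x_3,\zeta_3)$ describe a vortex pair of strengths $s$ and $-s$. Its first member will be denoted by $w$. Write
$$
\HH=a\log p+K(t,p,y),\qquad \varepsilon=\exp(\HH/a)=p\,e^{K/a}.
$$
Solving for $p$ gives $p=P(t,y,\varepsilon)=\varepsilon P_1+\varepsilon^2P_2+\cdots$, where
\begin{equation}\label{P12}
P_1=e^{-K(t,0,y)/a},\qquad P_2=-\frac1aP_1^2\,\partial_pK(t,0,y).
\end{equation}
With $t$ as the independent variable, the motion on an energy level is $dy/dt=-\{y,P\}$. First integrals $g(t,y,\varepsilon)$ thus satisfy
\begin{equation}\label{transport}
\partial_tg=\{g,P\},
\end{equation}
where the bracket is taken in $y$.

Let $d=x(z_3,\zeta)-x$. On the null geodesic parametrized by $t$, the function $K$ is singular at the three points
$$
t=0,\qquad t=\tau=d/\Gamma_2,\qquad t=\tau'=-d/\Gamma_1,
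$$
where $z_{12}$, $z_{13}$, $z_{23}$, respectively, vanish. By (\ref{Hcomplex}),
\begin{equation}\label{P1}
P_1=\frac{\Pi(y)}{t}\,\omega(t/d)\,\Psi(t,y),\qquad
\omega(\theta)=(1-\Gamma_2\theta)^\alpha(1+\Gamma_1\theta)^\beta,
\end{equation}
where $\alpha=-\Gamma_3/\Gamma_2\in(0,\frac12]$ and $\beta=-\Gamma_3/\Gamma_1\in[-1,0)$. The factor $\Psi$ is holomorphic at the total collision, and $\Psi(0,y)=1$.

Since $z_{12}=st/\lambda^2+\OO(t^2)$ and $\Gamma_1^2+\Gamma_2^2+2a=s^2$, the function
$$
\HH_{\rm pair}=-a\log\Pi
$$
is, up to a constant, the Hamiltonian (\ref{Hcomplex}) of the vortex pair. A change of the coordinate $z$ multiplies $t$ and $d$ by a common factor and $P_1$ by its inverse. So $\Pi$ and $\Psi$ do not depend on that choice.

If $\beta>-1$, let $\mu$ be the probability measure on the interval $[-1/\Gamma_1,1/\Gamma_2]$ with density proportional to $|\omega(\theta)/\theta|$. If $\beta=-1$, let $\mu$ be the unit mass at $-1/\Gamma_1$. We define
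\begin{equation}\label{JB}
J=\int\Psi(\theta d,y)\,d\mu(\theta),\qquad
B=\res_{t=0}P_2-\int_\tau^0\{\Pi,P_1\}\,dt .
\end{equation}
Up to a non-zero constant factor, $\Pi J$ equals $\int_\tau^{\tau'}P_1\,dt$ in the first case and $\res_{\tau'}P_1$ in the second.

\begin{lemma}\label{lem:periods}
The functions $J$ and $B/\Pi^2$ are first integrals of the vortex pair. They do not depend on the choice of the coordinate $z$.
\end{lemma}

\begin{proof}
By analytic continuation it is enough to prove this for $y$ in some open set, which we shall shrink without further notice. Let $\mathcal T$ be a closed disk in the $t$-plane containing $0,\tau,\tau'$, with small disks around these points removed. Call a first integral \emph{regular} if it is holomorphic and single-valued near $\{t\in\mathcal T,\ p=0\}$. By (\ref{transport}) its restriction to $p=0$ depends only on $y$.

Let $F\neq0$ be a single-valued meromorphic integral, of order $m$ along $p=0$. Then $F/\varepsilon^m$ is holomorphic and non-zero at a generic point of $p=0$. By (\ref{transport}) it continues holomorphically along every path in $\mathcal T$, with a restriction to $p=0$ which is independent of $t$. A loop could only multiply it by a constant, and this constant must then be one. So $F/\varepsilon^m$ is regular.

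In this way we obtain commuting regular integrals $g^1$, $g^2$ with $d\varepsilon\wedge dg^1\wedge dg^2\not\equiv0$. Suppose that their restrictions $g^1_0$, $g^2_0$ to $p=0$ are dependent, say $g^2_0=\phi(g_0^1)$. Then $g^2-\phi(g^1)$ vanishes to some order $m\geq1$, and we replace $g^2$ by $(g^2-\phi(g^1))/\varepsilon^m$. This lowers the order of vanishing of the above three-form. After finitely many steps $g_0=(g_0^1,g_0^2)$ is a pair of independent commuting functions of $y$. Any function of $y$ which commutes with $g_0$ is then a function of $g_0$.

Expand $g=(g^1,g^2)=g_0(y)+\varepsilon g_1(t,y)+\cdots$. Then
$$
\partial_tg_1=\{g_0,P_1\},
$$
and $g_1/P_1=\partial_pg|_{p=0}$ is single-valued. Near $t=0$ this says that $g_1$ is single-valued. Hence $\{g_0,\Pi\}=0$, and $g_1$ is holomorphic at $t=0$. Next,
\begin{equation}\label{g1}
g_1=\Big\{g_0,\int_\tau^tP_1\,dt\Big\}=\int_\tau^t\{g_0,P_1\}\,dt .
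\end{equation}
Indeed, the first two members have the same $t$-derivative, and a loop around $\tau$ multiplies both by $e^{2\pi\I\alpha}\neq1$. If $\beta>-1$, the first equality holds also with $\tau'$ in place of $\tau$. If $\beta=-1$, we argue at $\tau'$ as at $t=0$. In both cases $\{g_0,\Pi J\}=0$. Thus $\Pi$ and $J$ are functions of $g_0$, and they commute.

For $B$, consider the Lagrangian manifold on which $\varepsilon$ is constant and $g=g_0(y)$. Lift a small circle around $t=0$ to a closed curve on it,
$$
y(t)=y+\varepsilon y_1(t)+\OO(\varepsilon^2),
$$
with $y(t)$ in a fixed plane transversal to the level set of $g_0$. Then $dg_0(y_1)=-g_1$, so $y_1$ is holomorphic at $t=0$. We integrate a primitive of $-\Omega$ over this curve. Its $y$-part contributes $\OO(\varepsilon^3)$, by Cauchy's theorem. The rest is
$$
\oint p\,dt=2\pi\I\Big(\varepsilon\Pi+\varepsilon^2\big(\res_{t=0}P_2+d\Pi(y_1(0))\big)\Big)+\OO(\varepsilon^3).
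$$
Since $\Pi$ is a function of $g_0$, (\ref{g1}) shows that the coefficient of $2\pi\I\varepsilon^2$ is $B$. This action integral depends only on the Lagrangian manifold and on the homotopy class of the curve. Hence $B$ is a function of $g_0$, and it is independent of the coordinate.
\end{proof}

\subsection{The dipole limit}

We now let the two members of the real vortex pair approach each other. By Kimura's conjecture, as proved in \cite{Boatto-Koiller, Gustafsson, Drivas}, the equations of motion reduce in this limit to the geodesic equation, with the segment joining the vortices perpendicular to the velocity. If this segment and the time are both divided by the initial distance, the equations are analytic in that distance, so the trajectories converge as well. Hence, if a first integral has a locally uniform limit on the unit tangent bundle, the limit is constant along geodesics.

We evaluate $J$ and $B$ in a normal coordinate at $w$. Then $x=\zeta=0$, $z_3=d$, $\zeta_3=\bar d$, and on $p=0$ we have $z_1=\Gamma_2t$, $z_2=-\Gamma_1t$. Since $\Gamma=0$ and $\sum\Gamma_jz_j$ is independent of $t$, the Taylor expansion of the last line of (\ref{Hcomplex}) is independent of $t$ up to and including order two. For $t=\OO(|d|)$ this gives
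\begin{equation}\label{Psi}
\Psi=1-\frac s2f''(0)\,t^2+t\cdot\OO(|d|^2).
\end{equation}
Consequently
$$
J=1-\frac s2f''(0)\,d^2\int\theta^2d\mu+\OO(|d|^3).
$$
Divide $J-1$ by the first integral $\exp(-\HH_{\rm pair}/s^2)$, which is asymptotic to a constant times $|d|^2$. We see that the quadratic differential $\nabla^2f$, evaluated on the unit tangent, is constant along all geodesics. Differentiating along a geodesic and varying its direction gives $\nabla^3f=0$ and $\bar\nabla\nabla^2f=0$. By (\ref{commutator}) the second equation means that $\kappa\,df=0$. So $M$ is a flat torus unless $df=0$. \emph{From now on we assume that $f=0$.}

To compute $B$ we start with $\partial_pK$ at $p=0$. By (\ref{normal}),
$$
\partial_pz_j=\kappa_0x_j^2\,\partial_p\zeta_j+\OO(t^3)\qquad(j=1,2).
$$
The explicit dependence on $\zeta_1$, $\zeta_2$ cancels in all terms of $K$ except those containing $\log\lambda$, because $\Gamma_1\partial_p\zeta_1+\Gamma_2\partial_p\zeta_2=0$. Up to $\OO(t^2)$ there are thus only two contributions, from $a\log z_{12}$ and from $\log\lambda$:
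$$
\partial_pK=\kappa_0t\Big(\frac{\Gamma_1^3+\Gamma_2^3}{s^2}+\frac{2a}{s}\Big)+\OO(t^2)
=\kappa_0t\,\frac{s^2-a}{s}+\OO(t^2).
$$
By (\ref{P12}) and (\ref{P1}),
\begin{equation}\label{resP2}
\res_{t=0}P_2=-\kappa_0\,\frac{s^2-a}{as}\,\Pi^2 .
\end{equation}

For the second term in $B$ we need $\dot d=\{d,\HH_{\rm pair}\}$. Up to a constant,
$$
\HH_{\rm pair}=-s^2\log\big((z-z_3)(\zeta-\zeta_3)\lambda(z,\zeta)\lambda(z_3,\zeta_3)\big)+R,
$$
where $R$ vanishes to second order on the diagonal. At our point (\ref{normal}) gives
$$
\dot x=\frac s{\zeta_3}+\frac{\partial_\zeta R}{s},\quad
\dot\zeta=-\frac sd+\OO(|d|),\quad
\dot z_3=\frac s{\zeta_3}+s\kappa_0d-\frac{\partial_{\zeta_3}R}{s}+\OO(|d|^2).
$$
As $(\partial_\zeta+\partial_{\zeta_3})R=\OO(|d|^2)$, it follows that
$$
\dot d=\dot z_3-\kappa_0d^2\dot\zeta-\dot x+\OO(|d|^2)=2s\kappa_0d+\OO(|d|^2).
$$
Thus $\{\log\Pi,\log d\}=2s\kappa_0/a+\OO(|d|)$. By (\ref{P1}),
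$$
\frac{\{\Pi,P_1\}}{\Pi^2}=-\frac{\omega'(t/d)}{d}\,\Psi\,\{\log\Pi,\log d\}+\frac{\omega(t/d)}t\,\{\log\Pi,\Psi\}.
$$
The last term is bounded for $t$ between $\tau$ and $0$. This is because the Hamiltonian field of $\log\Pi$ is $\OO(1/|d|)$, while $(\Psi-1)/t$ vanishes to second order at all total collisions, by (\ref{Psi}). Since $\omega(0)=1$ and $\omega(\tau/d)=0$, integration gives
$$
\frac1{\Pi^2}\int_\tau^0\{\Pi,P_1\}\,dt=-\frac{2s\kappa_0}{a}+\OO(|d|).
$$
Together with (\ref{resP2}) this yields
\begin{equation}\label{Blimit}
\frac B{\Pi^2}=\frac{s^2+a}{4as}\,\kappa(w)+\OO(|d|).
\end{equation}
Here $s^2+a=\Gamma_3^2-\Gamma_1(\Gamma_1+\Gamma_3)<0$. So $\kappa$ is constant along geodesics, and hence constant.

\subsection{Hyperbolic surfaces}

It remains to exclude $\kappa<0$. In that case the normal coordinates are uniformizing coordinates, and they are related by M\"obius maps. Such a map changes $h(z,z')$ only by a sum of two functions of one variable. Therefore
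$$
D(z,z')=2h(z,z')-h(z,z)-h(z',z')
$$
is invariantly defined.

This function is not identically zero. For if it were, then $\partial_z\partial_{z'}h=0$, and $4\pi\,\partial_z\partial_{z'}G$ would differ from $-(z-z')^{-2}$ by a holomorphic bidifferential on $M\times M$. Then $dz\,dz'/(z-z')^2$ would be invariant under deck transformations acting on $z'$ alone, which it is not. Thus
$$
D(z,z')=(z-z')^m\Big(b\Big(\frac{z+z'}2\Big)+\OO\big((z-z')^2\big)\Big),
$$
where $m\geq2$ is even and $b(z)\,dz^m$ is a non-zero holomorphic differential.

On $\zeta_1=\zeta_2=\zeta_3=0$ we have $x=z$, and the last line of (\ref{Hcomplex}) equals $\sum_{j<k}\Gamma_j\Gamma_kD(z_j,z_k)$. Therefore, on $\zeta=\zeta_3=0$,
\begin{equation}\label{Jhyp}
J=1-\frac1a\Big(M_0\,b(x)\,d^m+M_1\,b'(x)\,d^{m+1}\Big)+\OO(d^{m+2}).
\end{equation}
Here $M_i=\int(S_i(\theta)-S_i(0))\,d\mu(\theta)$, with
$$
S_i(\theta)=\sum_{j<k}\Gamma_j\Gamma_k\,\xi_{jk}^m\Big(\frac{\xi_j+\xi_k}2\Big)^i,\qquad
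\xi=(\Gamma_2\theta,\,-\Gamma_1\theta,\,1).
$$
We claim that $M_0$ and $M_1$ are not both zero.

If $m=2$, then $S_1=-\frac12\big(\sum\Gamma_j\xi_j\big)\big(\sum\Gamma_j\xi_j^2\big)=-\frac12\Gamma_3(\Gamma_3+as\theta^2)$, so $M_1\neq0$. If $\Gamma_1=\Gamma_3$, then $\mu$ is concentrated at the point where $\xi=(2,1,1)$, and $M_1=-\Gamma_1^2$.

Let finally $m\geq4$ and $\Gamma_1>\Gamma_3$. Set $\chi(u)=u^2-u^m$. For all $\theta$ we have $\sum_{j<k}\Gamma_j\Gamma_k\xi_{jk}^2=-\Gamma_3^2=S_0(0)$. With $u=|\xi_{12}|$ and $v=|\xi_{13}|$ this gives
$$
S_0(\theta)-S_0(0)=\Gamma_1\big(|\Gamma_2|\chi(u)-\Gamma_3\chi(v)\big)+\Gamma_3|\Gamma_2|\,\chi(|\xi_{23}|).
$$
In the interior of the support of $\mu$ we have $0<|\xi_{23}|<1$ and, since $|\Gamma_2|\geq2\Gamma_3$,
$$
0\leq v\leq u\leq\frac{1+v}2\leq1 .
$$
By convexity $1-v^{m-2}\leq2(1-u^{m-2})$, so that $\chi(v)\leq2\chi(u)$. Hence $M_0>0$, and the claim is proved.

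The bracket $\{J,\HH_{\rm pair}\}$ vanishes, so it has no pole along $\zeta=\zeta_3$. This means that $(\partial_x+\partial_{x_3})J=0$ there, in other words that (\ref{Jhyp}) is independent of $x$. By the claim, $\nabla^2b=0$ at the origin, which was an arbitrary point. Now (\ref{commutator}) gives
$$
\bar\nabla\nabla b=\frac m2\,\kappa b,\qquad \bar\nabla\nabla^2b=\Big(m+\frac12\Big)\kappa\,\nabla b .
$$
So $\nabla b=0$ and then $b=0$, a contradiction. We have arrived at

\begin{theorem}\label{thm:neutral}
If three vortices of total strength zero are integrable, then $M$ is a round sphere or a flat torus.
\end{theorem}


\section{The integrable cases}\label{sec:list}

\subsection{Three or more vortices}

On a round sphere in $\R^3$, let $\mathbf M=\sum\Gamma_j\xi_j$, where the $\xi_j$ are the position vectors of three vortices. The functions $\HH$, $|\mathbf M|^2$ and one component of $\mathbf M$ commute. The first two are independent functions of the mutual distances and the third is not rotation invariant, so the three are independent. On a flat torus with $\Gamma=0$, the real and imaginary parts of $\sum\Gamma_jz_j$ commute with each other and with $\HH$, and the three are independent. These are the classical cases. With Theorems~\ref{thm:nonneutral} and \ref{thm:neutral} we obtain the main result.

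\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented surface with a real analytic metric. A system of $n\geq3$ point vortices on $M$, of arbitrary non-zero real strengths, is integrable in the sense of Definition~\ref{def:integrable} if and only if $n=3$ and one of the following holds:
\begin{enumerate}
\item[\rm(i)] $M$ is a round sphere;
\item[\rm(ii)] $M$ is a flat torus and $\Gamma_1+\Gamma_2+\Gamma_3=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
On a flat torus one often omits the last term in (\ref{H}) and works on $M^n$ also when $\Gamma\neq0$, as in \cite{Kilin-Artemova, Modin-Viviani}. The arguments for flat tori in Section~\ref{sec:triple} make no use of that term, so the conclusion is the same for this model.
\end{remark}

\subsection{Integrable vortex pairs without continuous symmetry}

Let $ds_0$ be the round metric on the unit sphere in $\R^3$, and let $A={\rm diag}(A_1,A_2,A_3)$ with $0<A_1<A_2<A_3$. Consider the metric
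\begin{equation}\label{metricA}
ds^2=\frac{ds_0^2}{\langle A\xi,\xi\rangle}.
\end{equation}

\begin{theorem}\label{thm:pair}
The metric {\rm(\ref{metricA})} has no non-zero Killing field. Nevertheless a pair of opposite vortices $\xi$, $\eta$ is integrable for it, with the real analytic first integral
$$
F=\frac{\langle A\xi,\eta\rangle}{\sqrt{\langle A\xi,\xi\rangle\langle A\eta,\eta\rangle}} .
$$
\end{theorem}

\begin{proof}
Set $\mathcal A={\rm diag}(A_1,A_2,A_3,0)$ and $\mathcal L={\rm diag}(-1,-1,-1,1)$. The map $\xi\mapsto\mathbf x=(\xi,1)/\sqrt{\langle A\xi,\xi\rangle}$ identifies the sphere with a component $\Sigma$ of the intersection of the quadrics
$$
\langle\mathcal L\mathbf x,\mathbf x\rangle=0,\qquad\langle\mathcal A\mathbf x,\mathbf x\rangle=1 .
$$
Write the points of the cone as $\rho\cdot(\xi,1)$. Up to constant factors, dividing the volume form of $\R^4$ by the differential of the first quadratic form gives $\rho\,d\rho\wedge{\rm vol}_0$. Dividing this by the differential of $\rho^2\langle A\xi,\xi\rangle$ gives ${\rm vol}_0/\langle A\xi,\xi\rangle$, which is the area form of (\ref{metricA}). The Poisson bracket of two functions $u$, $v$ on $\Sigma$ is therefore a constant multiple of Sklyanin's bracket $\det({\rm grad}\,u,{\rm grad}\,v,\mathcal L\mathbf x,\mathcal A\mathbf x)$.

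Let $\mathbf y\in\Sigma$ correspond to $\eta$. In a stereographic coordinate the terms with $H$ in (\ref{H}) cancel, so $\HH$ is a multiple of the logarithm of
$$
|z_{12}|^2\lambda(z_1)\lambda(z_2)=\frac{|\xi-\eta|^2}{\sqrt{\langle A\xi,\xi\rangle\langle A\eta,\eta\rangle}}=2\langle\mathcal L\mathbf x,\mathbf y\rangle .
$$
Also $F=\langle\mathcal A\mathbf x,\mathbf y\rangle$. The strengths being opposite, the bracket of these two bilinear functions is proportional to
$$
\det(\mathcal L\mathbf y,\mathcal A\mathbf y,\mathcal L\mathbf x,\mathcal A\mathbf x)
-\det(\mathcal L\mathbf x,\mathcal A\mathbf x,\mathcal L\mathbf y,\mathcal A\mathbf y)=0 .
$$
For $\xi=(1,0,0)$ and $\eta$ close to $\xi$, the leading terms of $\langle\mathcal L\mathbf x,\mathbf y\rangle$ and $1-F$ are multiples of $\eta_2^2+\eta_3^2$ and $A_2\eta_2^2+A_3\eta_3^2$. So the two functions are independent.

A Killing field is conformal, hence given by a matrix $C$ in the Lorentz algebra of $\mathcal L$. The metric (\ref{metricA}) is the one induced by $-\mathcal L$ on $\Sigma$, so the flow of $C$ must preserve $\Sigma$. Thus $\langle\mathcal AC\mathbf x,\mathbf x\rangle$ vanishes on the cone, which means that the commutator $[\mathcal L^{-1}\mathcal A,C]$ is a scalar matrix. Its trace is zero, so it vanishes. As $\mathcal L^{-1}\mathcal A$ has distinct eigenvalues, $C$ is diagonal and therefore zero.
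\end{proof}

\begin{remark}
In the dipole limit $F$ gives a first integral of the geodesic flow which is quadratic in the velocity. So (\ref{metricA}) is a Liouville metric, as in the question of \cite{Boatto-Koiller}. By Theorem~\ref{thm:main}, a third vortex of any strength destroys the integrability.
\end{remark}


\section{Remarks on the plane and on planar domains}

Proposition~\ref{prop:strain} and Section~\ref{sec:four} use only the local form (\ref{Hcomplex}) of the Hamiltonian. The Kirchhoff--Routh Hamiltonians of the plane, of the hyperbolic plane, and of a planar domain with prescribed circulations all have this form, with $N=n$. Hence the same proof gives

\begin{theorem}\label{thm:plane}
In the plane, in the hyperbolic plane, and in any planar domain with a hydrodynamic Green function, $n\geq4$ point vortices of arbitrary non-zero real strengths are not integrable in the sense of Definition~\ref{def:integrable}. In particular, the planar problem is not Liouville integrable by rational first integrals for any choice of strengths.
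\end{theorem}

This does not conflict with the integrable four-vortex motions of B.~Eckhardt \cite{Eckhardt}, or with their counterparts on the sphere (see \cite{Modin-Viviani}). Those take place on proper invariant submanifolds, where the momentum vanishes.

\begin{example}
For three vortices in the upper half-plane, $H(z,w)=\log|z-\bar w|$. If $\Gamma\neq0$, then
$$
V={\rm constant}-\Gamma\sum_j\Gamma_j\log(w-\bar w+x_j)=V(0)+\frac{W_2}{2(w-\bar w)^2}+\OO(|x|^3).
$$
So the system is not integrable for any strengths with non-zero sum. Compare the perturbative result in \cite{Yang}.
\end{example}


\section{Appendix 1: Leading terms of first integrals}

Give positive integer weights to the coordinates of $\C^m$, and the same weights to their differentials. A non-zero meromorphic germ $F$ at the origin then has an order ${\rm ord}\,F$, and a leading term $F^\circ$ which is a weighted homogeneous rational function. The same holds for differential forms. The following is Ziglin's lemma \cite{Ziglin-1982}. We include the usual proof, to make clear that weights cause no difficulty.

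\begin{lemma}\label{lem:ziglin}
If $F_1,\dots,F_r$ are functionally independent meromorphic germs, then there are $r$ polynomials in $F_1,\dots,F_r$ whose leading terms are functionally independent.
\end{lemma}

\begin{proof}
The integer ${\rm ord}(dF_1\wedge\dots\wedge dF_r)-\sum{\rm ord}\,F_i$ is non-negative, and it is zero exactly when the leading terms are independent. If they are dependent, they satisfy a polynomial relation $\Phi(F_1^\circ,\dots,F_r^\circ)=0$. We take $\Phi$ of minimal degree. We may also take it homogeneous, say of weight $\nu$, for the weights ${\rm ord}\,F_i$, and assume that it involves the last variable.

Then ${\rm ord}\,\Phi(F)>\nu$, while ${\rm ord}\,(\partial_r\Phi)(F)=\nu-{\rm ord}\,F_r$ by minimality. Replacing $F_r$ by $\Phi(F)$ multiplies the wedge product by $(\partial_r\Phi)(F)$, and so decreases the above integer. After finitely many steps it is zero.
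\end{proof}


\section{Appendix 2: Covariant derivatives and the round sphere}

We use the affine connection $r=2\,\partial_z\log\lambda$ of the metric, which satisfies $\partial_{\bar z}r=-\frac12\kappa\lambda^2$. See \cite[Appendix~1]{Gustafsson} for background. For a differential $b\,dz^m$, not necessarily holomorphic, set
$$
\nabla b=\partial_zb-mrb,\qquad\bar\nabla b=\lambda^{-2}\,\partial_{\bar z}b .
$$
These are differentials of orders $m+1$ and $m-1$, and
\begin{equation}\label{commutator}
\bar\nabla\nabla b=\nabla\bar\nabla b+\frac m2\,\kappa\,b .
\end{equation}
In a normal coordinate $r(z,0)=0$. Hence $\nabla^kb$ at the origin is the ordinary $k$th derivative of $b(z,0)$.

Let now $\mathtt g=0$, and let $Z$ be a global coordinate. Subtracting the Schwarzian derivative $\{Z,z\}_2$ from the projective connection of the metric gives a quadratic differential:
\begin{equation}\label{q}
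q=\partial_zr-\frac12r^2-\{Z,z\}_2,\qquad\bar\nabla q=-\frac12\nabla\kappa .
\end{equation}
In a normal coordinate $q(z,0)=-\{Z,z\}_2$. The function $\varrho$ in Section~\ref{sec:three} equals $2\varphi+\log\lambda$ in the coordinate $Z$, so that $4\bar\nabla\nabla\varrho=\Delta\varrho={\rm constant}-\kappa$.

\begin{lemma}\label{lem:round}
If $q=6\nabla^2\varrho$ and $\nabla q=0$, then $\kappa$ is constant.
\end{lemma}

\begin{proof}
By (\ref{commutator}), $\bar\nabla\nabla^2\varrho=-\frac14\nabla\kappa+\frac12\kappa\nabla\varrho$. Applying $\bar\nabla$ to the two assumptions therefore gives
$$
\nabla\kappa=3\kappa\nabla\varrho,\qquad\nabla^2\kappa=2\kappa q .
$$
The first of these implies $\nabla^2\kappa=\frac12\kappa q+9\kappa(\nabla\varrho)^2$. By the Gauss--Bonnet theorem $\kappa\not\equiv0$, so $q=6(\nabla\varrho)^2$ by analyticity. Applying $\nabla$ once more gives $0=12\nabla\varrho\,\nabla^2\varrho=12(\nabla\varrho)^3$. Hence $\nabla\varrho=0$, and then $\nabla\kappa=0$.
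\end{proof}


\end{document}
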